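\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\CZ}{\operatorname{CZ}}
\newcommand{\jj}{\mathsf{j}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Two or infinity for convex bodies]{Two or infinitely many closed characteristics on every convex body in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
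We prove that the boundary of an arbitrary convex body in $\R^4$ carries either exactly two or infinitely many prime closed characteristics. If there are exactly two, then they form a Hopf link and the ratio of their actions is irrational. The dichotomy was known for smooth boundaries, by work of Hofer-Wysocki-Zehnder and of Cristofaro-Gardiner-Hryniewicz-Hutchings-Liu. We assume no regularity, so the theorem covers all convex polytopes and all convex energy levels of class $C^1$ or $C^2$. In this generality characteristics solve a differential inclusion, and there is no flow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The main result and corollaries}

Identify $\R^4$ with $\C^2$, let $J$ be multiplication by $i$, and let $\omega(u,v)=\langle Ju,v\rangle$. A {\bf convex body} is a compact convex set $K\subset\R^4$ with nonempty interior. Place the origin in the interior of $K$, and let $H$ be the convex function which is positively homogeneous of degree two and satisfies $K=\{H\le 1\}$. A {\bf closed characteristic} of $K$ is a periodic Lipschitz map $z:\R\to\partial K$ such that
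\begin{equation}
\label{eqn:inclusion}
\dot z(t)\in J\,\partial H(z(t))\qquad\text{for almost every } t,
\end{equation}
where $\partial H$ is the subdifferential. Up to parametrization, this says that $\dot z$ lies in $J$ times the outer normal cone of $K$. The {\bf action} of $z$ over one period is the integral of the Liouville form $\lambda_0=\frac12\omega(z,\cdot)$, and it equals the period. We call $z$ {\bf prime} when it is taken with its minimal period, and we identify closed characteristics that differ by a shift of time. When $\partial K$ is smooth, the prime closed characteristics are the simple Reeb orbits of $\lambda_0|_{\partial K}$.

We will prove:

\begin{theorem}
\label{thm:main}
Every convex body in $\R^4$ has either exactly two or infinitely many prime closed characteristics. If there are exactly two, then they form a Hopf link and the ratio of their actions is irrational.
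\end{theorem}

\begin{remark}
For $C^\infty$ boundaries with positive curvature, the dichotomy is due to Hofer-Wysocki-Zehnder \cite{convex}. For all $C^\infty$ star-shaped boundaries it is due to Cristofaro-Gardiner-Hryniewicz-Hutchings-Liu \cite{CGHHL}. What is new here is that nothing is assumed about $\partial K$ beyond convexity. Solutions of \eqref{eqn:inclusion} can branch and merge, and a closed characteristic has no linearized return map.
\end{remark}

The theorem applies in particular to convex polytopes. It also has content for classical solutions of Hamilton's equations:

\begin{corollary}
Let $F:\R^4\to\R$ be convex, proper and of class $C^1$, and let $c>\min F$. Then $\dot z=J\nabla F(z)$ has either two or infinitely many periodic solutions on $F^{-1}(c)$, up to shifts of time.
\end{corollary}

\begin{proof}
The vector field $\nabla F$ is a continuous nonvanishing outer normal of $K=\{F\le c\}$. So the periodic solutions are reparametrizations of the closed characteristics of $K$.
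\end{proof}

The second sentence of Theorem~\ref{thm:main} gives ways to exclude the finite case.

\begin{corollary}
\label{cor:criteria}
A convex body $K\subset\R^4$ has infinitely many prime closed characteristics in each of the following cases:
\begin{enumerate}[(a)]
\item Two distinct prime closed characteristics have commensurable actions.
\item $K$ is invariant under a nonabelian finite group $G$ of linear symplectic maps.
\end{enumerate}
\end{corollary}

\begin{proof}
Case (a) is immediate. In case (b), suppose there are exactly two. Their actions differ, so $G$ preserves each of them and acts on it by time shifts. This gives a homomorphism $G\to S^1\times S^1$. An element of the kernel fixes two disjoint loops in $\partial K$ pointwise, so its fixed subspace has dimension at least three. This subspace is symplectic because the element has finite order, so it is all of $\R^4$. Hence $G$ is abelian, a contradiction.
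\end{proof}

For example, regard $\R^4$ as the quaternions, with $J$ acting on the left. Then (b) applies to the standard $24$-cell and $600$-cell, which are invariant under right multiplication by the quaternion group.

\subsection{Some history and related results}

Weinstein \cite{Weinstein} and Rabinowitz \cite{Rabinowitz} found one closed characteristic on smooth convex and star-shaped hypersurfaces respectively. Clarke \cite{Clarke79,Clarke81} introduced the dual action principle and used it to obtain one on an arbitrary convex body. A second closed characteristic was found under smoothness and strict convexity assumptions by Ekeland-Hofer \cite{EH} and others; see \cite{Ekeland}.

In dimension four, Hofer-Wysocki-Zehnder \cite{convex} constructed a disk-like global surface of section on every smooth convex energy level with positive curvature. They deduced the two or infinity dichotomy from a theorem of Franks \cite{Franks92}, and later conjectured that it holds for all smooth star-shaped hypersurfaces \cite{fols}. Embedded contact homology (ECH) has since given two orbits for every smooth Reeb flow on a closed three-manifold \cite{CGH}, the dichotomy for nondegenerate contact forms \cite{CGHP,CDR}, and finally the conjecture itself \cite{CGHHL}. See \cite{Hut26} for a recent survey. All of these results concern smooth flows.

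Nonsmooth convex bodies have meanwhile become important in symplectic geometry. Closed characteristics on products of convex bodies are Minkowski billiard trajectories \cite{AO}, those on four-dimensional polytopes can be studied by computer \cite{CH}, and the counterexample to Viterbo's conjecture in \cite{HKO} is a polytope. Existence results for generalized Reeb orbits on Lipschitz hypersurfaces appear in \cite{Lip}. The closest work to ours, apart from \cite{convex,CGHHL}, is that of Abbondandolo-Edtmair-Kang \cite{AEK}. They proved that a shortest closed characteristic on a smooth uniformly convex body in $\R^4$ bounds a disk-like global surface of section, and we rely on this.

\subsection{Idea of the proof and organization of the paper}

We follow the scheme of \cite{CGHHL}. There one assumes that there are finitely many orbits and approximates by nondegenerate contact forms. The $U$-map on ECH then supplies holomorphic curves whose energy is too small for them to break. These give surfaces of section whose boundary orbits have uniformly bounded action. Finally one passes to the limit and applies Franks's theorem.

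For a general convex body this scheme meets three obstacles. First, there is no limiting flow or return map. Second, arbitrarily close to a closed characteristic, the approximating flows may have many closed orbits with arbitrary rotation numbers, so a periodic point found for an approximation may give nothing new in the limit. Third, there is no apparent reason why every closed characteristic of $K$ should be a limit of closed orbits of the approximations.

The main observation is that the energy condition which prevents breaking is open in the $C^0$ topology on contact forms. A perturbation which is $C^0$-small can turn an approximate solution of \eqref{eqn:inclusion} into a true Reeb orbit. Therefore \emph{every} closed approximate solution, provided that it follows the smooth flow near the shortest orbits, is a periodic orbit of a flow with a disk-like global surface of section, and the binding is always the same. This deals with the third obstacle. Cutting a curve at its near-returns then bounds its action in terms of two linking numbers, which replaces convergence of the sections and deals with the first. For the second, we apply Brouwer's lemma on a covering space from which the unwanted periodic points have been deleted.

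Section~\ref{sec:prelim} collects background. Section~\ref{sec:sections} constructs the surfaces of section, Section~\ref{sec:bounds} proves the action bound, and Section~\ref{sec:proof} completes the proof.

\subsection{Some open questions}

We do not know whether the dichotomy holds for all star-shaped domains with Lipschitz boundary. Convexity enters our proof through Theorem~\ref{thm:AEK} and Lemmas~\ref{lem:persist} and~\ref{lem:winding}. We also do not know whether a polytope can have exactly two prime closed characteristics.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Approximate characteristics}

Let $S\subset\R^4$ be the unit sphere, with contact structure $\xi=\ker\lambda_0|_S$. For a smooth function $f$ on $S$, define
\begin{equation}
\label{eqn:Rf}
R_f(x)=2f(x)Jx+J\nabla^\xi f(x),
\end{equation}
where $\nabla^\xi f$ is the component of the gradient in $\xi$. Extend $f$ homogeneously of degree two. Then $R_f$ is the projection of $J\nabla f$ to $TS$. If $f>0$, then $R_f$ is the Reeb vector field of $\lambda_0/f$, and radial projection identifies it with the Reeb vector field on the boundary of $X_f=\{f\le1\}$.

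Fix $K$. Let $h=H|_S$, and let $\Rr(x)$ be the projection of $J\partial H(x)$ to $T_xS$. Radial projection identifies closed characteristics with periodic solutions of $\dot x\in\Rr(x)$. (When such a solution is lifted to $\partial K$, no radial term appears, because $\frac{d}{dt}H(z)=\langle p,\dot z\rangle$ for all $p\in\partial H(z)$ and almost all $t$.) We work on $S$ from now on. The {\bf action} of a curve $x$ in $S$ is $\A(x)=\int_x\lambda_0/h$.

For $\delta>0$, let $\Cc_\delta(x)\subset T_xS$ consist of the positive multiples of vectors at distance less than $\delta$ from the convex hull of $\bigcup_{|y-x|<\delta}\Rr(y)$. These are convex cones, and their union is open in $TS$. A {\bf $\delta$-curve} is a piecewise $C^1$ curve with velocity in $\Cc_\delta$. We always take $\delta$ so small that $\lambda_0(v)\ge c|v|$ on $\Cc_\delta$ for a fixed $c>0$, and we parametrize $\delta$-curves by action unless stated otherwise. Their speed is then uniformly bounded. The function $\omega(x_0,\cdot)$ increases along $\delta$-curves near $x_0$, so the action of a closed $\delta$-curve is bounded away from zero.

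\begin{lemma}
\label{lem:compact}
\begin{enumerate}[(a)]
\item Let $x_n$ be closed $\delta_n$-curves of bounded action, with $\delta_n\to0$. Then a subsequence converges uniformly to a closed characteristic, and the actions converge.
\item If $X_{h_k}$ are smooth convex bodies with $h_k\to h$ uniformly, then for each $\delta$ we have $R_{h_k}\in\Cc_\delta$ everywhere when $k$ is large.
\item For each $\delta$, every closed characteristic is a uniform limit of closed $\delta$-curves.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\Rr$ is upper semicontinuous with compact convex values. So (a) follows from the Arzel\`a-Ascoli theorem and the convergence theorem for differential inclusions \cite[\S1.4]{AC}. Part (b) follows from the convergence of subdifferentials \cite[Thm.\ 24.5]{Rock}. For (c), mollify and project to $S$.
\end{proof}

\subsection{ECH capacities}

We use the following properties of the ECH capacities $c_q(X_f)$, $q\ge1$; see \cite{qech,notes} and \cite[Lem.\ 3.1]{CGH}.
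\begin{itemize}
\item They are monotone under symplectic embeddings, and they are continuous in $f$ for the $C^0$ topology. They extend continuously to $K$.
\item If $B(a)$ is the ball of capacity $a$, then $c_{q+1}(X_f\sqcup B(a))\ge c_q(X_f)+a$. Also $c_q(B(a))=O(\sqrt q)$.
\item $c_q(X_f)$ is a sum of periods of closed orbits of $R_f$.
\item If $\lambda_0/f$ is nondegenerate, then $c_1(X_f)$ is the least $a$ such that some cycle $\eta$ in the ECH chain complex, made of generators of action at most $a$, satisfies $U[\eta]=[\emptyset]$. Here $U$ counts holomorphic currents of ECH index two in $\R\times S$ through $(0,y)$, where $y$ is any point not on a closed orbit and the almost complex structure is generic.
\end{itemize}

\subsection{Criteria for a global surface of section}

A closed orbit $e$ of a Reeb flow on $S$ {\bf bounds a section} if it is the boundary of an embedded disk whose interior is transverse to the flow and meets every other trajectory infinitely often in both time directions. In that case $S\setminus e$ is the mapping torus of the return map of the open disk, and every other closed orbit links $e$ positively.

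\begin{theorem}[\cite{AEK}]
\label{thm:AEK}
Let $X_f$ be a smooth convex body whose boundary has positive curvature, and let $e$ be a closed orbit of least period. Then $e$ bounds a section, and $c_1(X_f)$ is the period of $e$.
\end{theorem}

For the last assertion, \cite{AEK} shows that the least period equals the cylindrical capacity, and $c_1$ lies between these two numbers. The orbit $e$ is unknotted with self-linking number $-1$, and $\CZ(e)\ge3$ by \cite{convex}.

\begin{theorem}[{\cite[Thm.\ 1.3]{HS}}]
\label{thm:HS}
Let $\lambda_0/f$ be nondegenerate, and let $e$ be a simple closed orbit which is unknotted, has self-linking number $-1$, and has $\CZ(e)\ge3$. If every closed orbit of Conley-Zehnder index $2$ is linked with $e$, then $e$ bounds a section.
\end{theorem}

The next lemma is the form in which we use the principle that curves of low energy cannot break.

\begin{lemma}
\label{lem:nobreak}
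Let $f$ and $e$ be as in the first sentence of Theorem~\ref{thm:HS}. Suppose that every closed orbit other than $e$, including the iterates of $e$, has period greater than $c_1(X_f)$. Then $e$ bounds a section.
\end{lemma}

\begin{proof}
The only orbit sets of action at most $c_1(X_f)$ are $\emptyset$ and $e$, so the coefficient of $\emptyset$ in $Ue$ is nonzero. Let $\Lambda\ne e$ be a simple closed orbit. Choose points $y_n$ lying on no closed orbit and converging to $y\in\Lambda$, and choose an almost complex structure that is generic for all of them. For each $n$ there is a holomorphic current from $e$ to $\emptyset$ through $(0,y_n)$.

A subsequence converges to a broken current \cite[\S5.3]{notes}. No orbit set has action strictly between those of $\emptyset$ and $e$, so there is only one nontrivial level. Since $y\notin e$, we obtain a holomorphic current from $e$ to $\emptyset$ through $(0,y)$. Its intersection number with $\R\times\Lambda$ equals $\lk(e,\Lambda)$, and it is positive by positivity of intersections. Now apply Theorem~\ref{thm:HS}.
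\end{proof}

\section{Surfaces of section for nondegenerate perturbations}
\label{sec:sections}

From now on we assume that $K$ has only finitely many prime closed characteristics $\gamma_1,\ldots,\gamma_n$, with actions $A_1,\ldots,A_n$. Those of least action are called {\bf systoles}. The letters $C$ and $c$ denote positive constants that do not depend on the index $k$ introduced below.

\subsection{Setting the stage}

\subsubsection{Tubes}

\begin{lemma}
The curves $\gamma_j$ are embedded and pairwise disjoint.
\end{lemma}

\begin{proof}
Otherwise there are periodic solutions $a\ne b$, with periods $T_a$ and $T_b$, such that $a(0)=b(0)$. (At a self-intersection of $\gamma_j$, take the two loops into which it divides $\gamma_j$. Their periodic extensions differ because $\gamma_j$ is prime.) Following $a$ for $N$ periods and then $b$ for one period gives a periodic solution $z$. Its minimal period $T_z$ is at most $\max A_j$. For large $N$ it agrees with $a$ on $[0,T_z+T_a]$. Hence $z$ is $T_a$-periodic and $z=a$. It follows that $a$ is $T_b$-periodic and equals $b$, a contradiction.
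\end{proof}

Let $\jj(z_1,z_2)=(-\bar z_2,\bar z_1)$, so that $\xi_x=\C\cdot\jj x$. If $x\in S$ is near $\gamma_j(t_0)$, then $t\mapsto\omega(x,\gamma_j(t))$ has derivative at least $c$ near $t_0$, so it has a unique zero there. At this zero, $x$ is a positive multiple of
\begin{equation}
\label{eqn:tube}
\gamma_j(t)+w\cdot\jj\gamma_j(t)
\end{equation}
for a unique $w\in\C$. For small $\rho_0$ this gives bi-Lipschitz coordinates $(t,w)\in(\R/A_j\Z)\times\{|w|\le\rho_0\}$ on pairwise disjoint closed {\bf tubes} around the curves $\gamma_j$.

Differentiating $\omega(x,\gamma_j(t))=0$ shows that along a $\delta$-curve in the tube, $t$ increases at a rate between two positive constants. In particular, a closed $\delta$-curve that goes once around a tube is a graph over the $t$ circle, so it is isotopic to the core. The same construction, with uniform constants, gives coordinates centered on any closed $\delta$-curve near $\gamma_j$.

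\subsubsection{Convex approximations}

Choose smooth convex bodies $X_{h_k}$ whose boundaries have positive curvature, with $h_k\to h$ uniformly. After a generic perturbation, $\lambda_k=\lambda_0/h_k$ is nondegenerate and has a unique closed orbit $e_k$ of least period. Write $R_k$ for its Reeb vector field. Its flow preserves $\mu_k=\lambda_k\wedge d\lambda_k$, and the density of $\mu_k$ is bounded above and below independently of $k$.

\begin{lemma}
\label{lem:persist}
Every systole is a limit of closed orbits of $\lambda_k$, and the period of $e_k$ tends to the action $A$ of the systoles.
\end{lemma}

\begin{proof}
We use Clarke's dual principle \cite{Clarke79,AO,Ekeland}. Let $E$ be the space of loops $z\in W^{1,2}(\R/\Z,\R^4)$ with mean zero and $\int z^*\lambda_0=1$. Let $I(z)=\int H^*(-J\dot z)\,dt$, where $H^*$ is the Legendre transform. Then $\min_E I=A$, and the minimizers are obtained from the systoles by rescaling and translating. For the analogous functional $I_k$, each critical point $z$ on $E$ comes in the same way from a closed orbit of period $I_k(z)$. Since $I_k/I\to1$ uniformly, the second assertion follows.

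Two distinct systoles in $\partial K$ are not translates of each other. Indeed, \eqref{eqn:inclusion} is equivalent to $z\in\partial H^*(-J\dot z)$, and this set is convex. So all intermediate translates would be systoles too, contrary to finiteness.

Thus each systole $\gamma$ gives its own circle of minimizers. Let $\mathcal U\subset E$ be a closed $C^0$-neighborhood of this circle containing no other minimizer. Sublevel sets of $I$ are $C^0$-compact, so the infimum of $I$ on the boundary of $\mathcal U$ exceeds $A$. For large $k$ the minimum of $I_k$ on $\mathcal U$ is therefore attained in the interior. This gives closed orbits of $\lambda_k$ with periods tending to $A$. By Lemma~\ref{lem:compact} their limits are systoles, and $\gamma$ is the only systole represented in $\mathcal U$.
\end{proof}

After passing to a subsequence and relabeling, $e_k$ converges to a systole $\gamma_1$.

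\subsubsection{An incommensurable orbit}

The following combines the counting argument of \cite{CGH} with the perturbation argument of \cite{Irie}.

\begin{lemma}
\label{lem:irrational}
After passing to a subsequence and relabeling, $A_2/A_1$ is irrational, and there are simple closed orbits $b_k$ of $\lambda_k$ converging to the $l$-fold cover of $\gamma_2$ for some $l\ge1$.
\end{lemma}

\begin{proof}
We first show that $c_{q+1}(K)>c_q(K)$ for each $q$. Let $\chi\ge0$ be a nonzero smooth function on $S$ whose support misses all the $\gamma_j$, and fix $T>2c_{q+1}(K)$. By Lemma~\ref{lem:compact}(a), there is $\delta$ such that no closed $\delta$-curve of action at most $T$ meets the support of $\chi$. There is a small $s_0>0$ such that $R_{h_k-s\chi}\in\Cc_\delta$ for $0\le s\le s_0$ and all large $k$. So $c_{q+1}(X_{h_k-s\chi})$ is a sum of periods of closed orbits of $\lambda_k$. These sums form a countable set, so by continuity the capacity does not depend on $s$. The set $X_{h_k-s_0\chi}\setminus X_{h_k}$ contains a ball $B(a)$ with $a>0$ independent of large $k$. Hence $c_{q+1}(X_{h_k})\ge c_q(X_{h_k})+a$, and the claim follows in the limit.

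Call $\gamma_j$ visible if one of its covers is a subsequential limit of closed orbits of $\lambda_k$. Each $c_q(K)$ is a sum of actions of visible $\gamma_j$. If all of these actions were in $\Q A_1$, then the strictly increasing sequence $c_q(K)$ would lie in a discrete subgroup of $\R$, and so would grow at least linearly. But $c_q(K)=O(\sqrt q)$, since $K$ lies in a ball.
\end{proof}

\subsection{Admissible curves}

Let $P$ be the union of $\gamma_2$ and all the systoles. Define a Lipschitz function $d$ on $S$ by $d=|w|$ on the tubes around components of $P$, and $d=\rho_0$ elsewhere. Fix $\rho\in(0,\rho_0/4)$, to be specified in \S\ref{sec:choices}, and let
\[
Z=\{d\ge2\rho\}.
\]
We take $k$ so large that $e_k$ and $b_k$ lie in $\{d<\rho/4\}$.

\begin{definition}
Given $k$, a $\delta$-curve is {\bf $\delta$-admissible} if it is a reparametrized trajectory of $R_k$ in a neighborhood of the set of times at which $d\le\rho$.
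\end{definition}

An admissible curve that meets $\{d>\rho\}$ is disjoint from $e_k$ and $b_k$.

\begin{lemma}
\label{lem:move}
For each $\delta$ there is $\kappa>0$, independent of $k$, with the following property. Let $x$ be a $\delta/2$-admissible arc of action at least $1/2$, with an endpoint in $\{d\ge3\rho/2\}$. This endpoint can be moved to any point within distance $\kappa$, by a homotopy of an end piece of $x$ inside $\{d>\rho\}$, so that the result is $\delta$-admissible. If both endpoints lie in $\{d\ge3\rho/2\}$, then both can be moved.
\end{lemma}

\begin{proof}
There is $\tau\in(0,1/8)$, depending only on $\rho$, such that the end piece of action $\tau$ lies in $\{d\ge5\rho/4\}$. Add to it a vector of length $O(\kappa)$ times a cutoff function, and project to $S$. Positions change by $O(\kappa)$ and velocities by $O(\kappa/\tau)$.
\end{proof}

\subsection{Closing up admissible curves}

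We can now prove the main result of this section.

\begin{proposition}
\label{prop:section}
There is $\delta_0>0$, depending on $\rho$, such that the following holds for each $\delta\le\delta_0$ and all sufficiently large $k$. If $\Lambda$ is a closed $\delta$-admissible curve that meets $\{d>\rho\}$, then there is a nondegenerate contact form $\lambda'$ on $S$ such that:
\begin{enumerate}[(a)]
\item $\lambda'=\lambda_k$ near $\{d\le\rho\}$, and all Reeb trajectories of $\lambda'$ are $\delta$-admissible.
\item $e_k$ bounds a section for $\lambda'$.
\item $\lambda'$ has a closed orbit as $C^0$-close to $\Lambda$ as we like.
\end{enumerate}
In particular, $\lk(\Lambda,e_k)\ge1$.
\end{proposition}

\begin{proof}
Choose $\eta>0$ so that no closed characteristic has action in $(A_1,A_1+2\eta]$. By Lemma~\ref{lem:compact}(a), we can choose $\delta_0$ so that
\begin{equation}
\label{eqn:short}
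\text{every closed $\delta_0$-curve of action at most $A_1+2\eta$ lies in $\{d<\rho\}$.}
\end{equation}
Take $k$ so large that $R_k\in\Cc_\delta$, that $h_k/h$ is close to $1$, and that $e_k$ has period less than $A_1+\eta$. These conditions do not involve $\Lambda$.

{\em Step 1.} We may assume that $\Lambda$ is smooth and embedded. Indeed, the times at which $d\le\rho$ are covered by finitely many arcs of $R_k$-trajectories with endpoints in $\{d>\rho\}$. Replace these by nearby arcs lying on distinct nonperiodic trajectories. The rest of $\Lambda$ is subject only to an open convex condition on its velocity. So we can reconnect it to these arcs, round its corners, and put it in general position.

{\em Step 2.} Let $v$ be the tangent vector of $\Lambda$ with $\lambda_k(v)=1$. Then $v-R_k$ lies in $\xi$ and vanishes near $\{d\le\rho\}$. Since $\Lambda$ is transverse to $\xi$, formula \eqref{eqn:Rf} gives a smooth function $f$, supported in $\{d>\rho\}$, such that $f=0$ and $R_f=v-R_k$ along $\Lambda$.

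For small $\sigma>0$, choose $\chi:S\to[0,1]$ which equals $1$ near $\Lambda$, is supported within distance $\sigma$ of $\Lambda$, and satisfies $|d\chi|\operatorname{dist}(\cdot,\Lambda)\le\sigma$. A function of $\log\operatorname{dist}(\cdot,\Lambda)$ will do. Let $h'=h_k+\chi f$. Then $\Lambda$ is a closed orbit of $R_{h'}$, and
\[
R_{h'}=R_k+\chi R_f+fJ\nabla^\xi\chi .
\]
On the support of $\chi$, this differs by $O(\sigma)$ from $(1-\chi)R_k+\chi v$, evaluated at the nearest point of $\Lambda$. The cones are convex and their union is open, so $R_{h'}\in\Cc_\delta$ for small $\sigma$. Also $h'\to h_k$ uniformly as $\sigma\to0$.

We have $h'=h_k$ on $\{d\le\rho'\}$ for some $\rho'>\rho$, and the closed orbits contained in that set are nondegenerate. So a generic $C^\infty$-small perturbation of $h'$, vanishing on that set and to first order along $\Lambda$, makes $\lambda'=\lambda_0/h'$ nondegenerate. This gives (a) and (c).

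{\em Step 3.} Let $a_k$ be the minimum of $A_1+\eta$ and the periods of the closed orbits of $\lambda_k$ other than $e_k$, iterates included. By Theorem~\ref{thm:AEK}, $c_1(X_{h_k})<a_k$. By continuity, $c_1(X_{h'})<a_k$ if the perturbations in Step 2 are small enough. A closed orbit of $\lambda'$ with period less than $a_k$ lies in $\{d<\rho\}$ by \eqref{eqn:short}. It is therefore an orbit of $\lambda_k$, and so it is $e_k$. Lemma~\ref{lem:nobreak} now gives (b).
\end{proof}

\begin{corollary}
\label{cor:link}
$\lk(\gamma_j,\gamma_1)\ge1$ for all $j\ne1$.
\end{corollary}

\begin{proof}
For large $k$, the orbit $e_k$ is isotopic to $\gamma_1$ within its tube. If $\gamma_j\subset P$, then a cover of $\gamma_j$ is a limit of closed orbits of $\lambda_k$, and these link $e_k$ positively. If $\gamma_j\not\subset P$, apply Proposition~\ref{prop:section} to the curves given by Lemma~\ref{lem:compact}(c).
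\end{proof}

\section{Linking numbers and action bounds}
\label{sec:bounds}

\subsection{A covering space}
\label{sec:cover}

Let $m=l\cdot\lk(\gamma_2,\gamma_1)$, so that $m=\lk(b_k,e_k)$ for large $k$. Let $M$ and $M_k$ be the $m$-fold cyclic covers of $S\setminus\gamma_1$ and $S\setminus e_k$. They are identified away from a small tube around $\gamma_1$. We lift $d$, $\lambda_k$, $\mu_k$ and the notion of admissible curve without changing notation. The preimage $\widehat Z$ of $Z$ is compact and connected.

Choose a component $\hat\gamma_2$ of the preimage of $\gamma_2$. It covers $\gamma_2$ with degree $l$. Its tube contains a closed lift $\hat b_k$ of $b_k$, which goes once around that tube. Let
\[
V=M\setminus\hat\gamma_2,\qquad V_k=M_k\setminus\hat b_k .
\]
For small $r>0$, let $V_r$ be the compact manifold obtained from $M$ by deleting the parts of the tubes around $\gamma_1$ and $\hat\gamma_2$ where $d<r$. For fixed $r$ and large $k$, the orbits $e_k$ and $\hat b_k$ are isotopic to the cores of the deleted tubes. So both inclusions $V_r\subset V$ and $V_r\subset V_k$ are homotopy equivalences.

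Suppose that $e_k$ bounds a section for a form that agrees with $\lambda_k$ near $\{d\le\rho\}$, for instance for $\lambda_k$ itself. Let $\varphi$ be the return map. Then $M_k$ is the mapping torus of $\varphi^m$, and $\hat b_k$ corresponds to a fixed point. Thus
\begin{equation}
\label{eqn:annulus}
\text{$V_k$ is the mapping torus of $\varphi^m$ acting on an open annulus.}
\end{equation}
In particular $\pi_1(V)=\Z^2$, with basis the positively oriented meridians of the two deleted tubes.

Let $\theta_1,\theta_2:V\to\R/\Z$ be locally Lipschitz maps representing the dual basis, where $\theta_1$ is dual to the meridian at $\gamma_1$. On these two tubes we take them to be linear in $t$ and $\arg w$, so that $|d\theta_i|\le C/d$. The class $m\theta_1$ is the linking number with $\gamma_1$. By \eqref{eqn:annulus}, the Seifert longitude at $\gamma_1$ is homotopic to the meridian of $\hat\gamma_2$, so
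\begin{equation}
\label{eqn:theta2}
\theta_2=t/A_1\quad\text{on the tube around }\gamma_1.
\end{equation}

We write $\Delta\theta_i(x)$ for the real increment of $\theta_i$ along a path $x$. We also use this notation for paths in $V_k$ that are closed or have endpoints in $\widehat Z$, by homotoping them into $V_\rho$. The {\bf class} of a closed curve is $(\Delta\theta_1,\Delta\theta_2)\in\Z^2$.

Call a component of the preimage of $\gamma_2\cup\cdots\cup\gamma_n$ in $M$ {\bf extra} if it is not $\hat\gamma_2$. There are finitely many, and each has $\Delta\theta_1\ge1$ by Corollary~\ref{cor:link}. Our goal is to show that there are none.

We will need the average increments of $\theta_1$ and $\theta_2$. Apply Stokes' theorem on $V_r$ and let $r\to0$. The integral of $\lambda_k$ over a small meridian tends to zero, so
\begin{equation}
\label{eqn:flux}
\int_Vd\theta_1(R_k)\,\mu_k=\int_{\gamma_1}\lambda_k\longrightarrow A_1,\qquad
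\int_Vd\theta_2(R_k)\,\mu_k=\int_{\hat\gamma_2}\lambda_k\longrightarrow lA_2 .
\end{equation}

\subsection{Connecting curves}

Let $B_k(r,N)\subset M$ be the set of points whose $R_k$-trajectory, projected to $S$, meets $\{d<r\}$ during the time interval $[0,N]$. Such a trajectory spends time at least $cr$ in $\{d<2r\}$, a set of volume at most $Cr^2$. Since the flow preserves $\mu_k$,
\begin{equation}
\label{eqn:bad}
\mu_k(B_k(r,N))\le C(N+1)r .
\end{equation}
In particular almost every trajectory avoids $P$. So the flow of $R_k$ is defined almost everywhere on $V$, and it preserves $\mu_k$ there.

\begin{lemma}
\label{lem:connect}
For each $\delta$ there are $C,r>0$ such that the following holds for all large $k$. From any point of $\widehat Z$ to any other there is a $\delta$-admissible arc in $\{d\ge r\}$ of action at most $C$. In particular, $|\Delta\theta_1|$ and $|\Delta\theta_2|$ are bounded on these arcs independently of $k$.
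\end{lemma}

\begin{proof}
Let $\kappa$ be given by Lemma~\ref{lem:move}, and decrease it so that $d\ge3\rho/2$ within distance $\kappa$ of $\widehat Z$. Take $k$ so large that $R_k\in\Cc_{\delta/2}$. Since $\widehat Z$ is compact and connected, it suffices to join points $x,y\in\widehat Z$ at distance less than $\kappa/2$.

The ball $B$ of radius $\kappa/2$ around $x$ has measure at least some $v>0$ independent of $x$ and $k$. Choose an integer $N$ with $N>2\mu_k(M)/v$ for all $k$. By \eqref{eqn:bad}, we can choose $r<\rho$ so that $B'=B\setminus B_k(r,N)$ has measure at least $v/2$. The images of $B'$ at times $0,1,\ldots,N$ cannot be pairwise disjoint. So some trajectory goes from $B'$ to $B'$ in a time between $1$ and $N$, and it avoids $\{d<r\}$. Use Lemma~\ref{lem:move} to move its endpoints to $x$ and $y$.
\end{proof}

\subsection{Winding near $\hat\gamma_2$}

A trajectory passing very close to $\hat b_k$ may wind around it many times in a short time. By convexity, this can happen in only one direction.

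\begin{lemma}
\label{lem:winding}
Let $x$ be an admissible arc in the tube around $\hat\gamma_2$, with endpoints in $\widehat Z$ and contained in $\{d\le3\rho\}$. For large $k$,
\[
\Delta\theta_2(x)\ge-C(1+\A(x)).
\]
\end{lemma}

\begin{proof}
Use the coordinates \eqref{eqn:tube} centered on $\hat b_k$, and call them $(t',w')$. As $k\to\infty$ they converge uniformly to $(t,w)$. So $\Delta\theta_2(x)$ differs from the increment of $\arg w'/2\pi$ by at most $C(1+\A(x))$. It suffices to bound the angular velocity of $w'$ from below. Where $d\ge\rho$ we have $|w'|\ge c$, and this is clear.

Where $d\le\rho$, the arc is a trajectory of $R_k$. Regard it and $b_k$ as curves on $\partial X_{h_k}$, and let $y(s)=b_k(t'(s))$. Both $\dot x$ and $\dot y$ are bounded, and each is a positive multiple of $J$ times the outer normal. By convexity, $\omega(x-y,\dot x)\ge0$ and $\omega(y-x,\dot y)\ge0$. Hence $v=x-y$ satisfies $\omega(v,\dot v)\ge0$.

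Write $v=ay+u$, where $a\in\R$ and $u=(1+a)w'\jj y$. Since $x$ and $y$ lie on $\partial X_{h_k}$ and the functions $h_k$ are uniformly Lipschitz, $|a|\le C|u|$. We have $\omega(y,u)=0$, and therefore $\omega(y,\dot u)=-\omega(\dot y,u)$. Expanding gives
\[
0\le\omega(v,\dot v)=\omega(u,\dot u)+O(|u|^2)=|u|^2\Big(\frac{d}{ds}\arg w'+O(1)\Big).\qedhere
\]
\end{proof}

\subsection{The action bound}

\begin{proposition}
\label{prop:bound}
For each $\zeta=(q,p)\in\Z^2$ there is $T>0$ such that, for all large $k$, every closed $\delta_0/2$-admissible curve $\beta$ in $V_k$ of class $\zeta$ has $\A(\beta)\le T$.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $\rho$, $\delta_0$ and $\zeta$. Suppose first that $\beta$ lies in a single tube. Then $\zeta$ determines how many times $\beta$ goes around it, by \eqref{eqn:theta2} for the tube around $\gamma_1$ and by Corollary~\ref{cor:link} for the others. This bounds $\A(\beta)$. So we may assume that $\beta$ lies in no tube.

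{\em Step 1. The part of $\beta$ in $\widehat Z$ has bounded action.} Project $\beta$ to $S$, where it has linking number $mq$ with $e_k$. Let $\kappa$ be given by Lemma~\ref{lem:move} for $\delta_0$, decreased as in the proof of Lemma~\ref{lem:connect}. Let $B$ be a ball of radius $\kappa/2$ centered in $Z$. Suppose that $\beta$ visits $B$ at $\nu$ times, which cut it into $\nu$ arcs of action at least $1$.

By Lemma~\ref{lem:move}, each of these arcs can be closed up to a $\delta_0$-admissible closed curve. The sum of these curves is homologous to $\beta$ in $S\setminus e_k$, and each links $e_k$ at least once by Proposition~\ref{prop:section}. Hence $\nu\le mq$. This bounds the action of $\beta$ in $B$, and finitely many such balls cover $Z$.

{\em Step 2. Deep arcs.} A deep arc is a component of the part of $\beta$ in $\{d<3\rho\}$ that meets $\{d<2\rho\}$. Each deep arc has action at least $c$ in $\widehat Z$, so by Step 1 their number is bounded. The rest of $\beta$ lies in $\widehat Z$. So it has bounded action and makes a bounded contribution to $\Delta\theta_1$ and $\Delta\theta_2$.

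{\em Step 3. Deep arcs not near $\gamma_1$ have bounded action.} For such an arc $x$, Corollary~\ref{cor:link} gives $\Delta\theta_1(x)\ge c\A(x)-C$. A deep arc $x$ near $\gamma_1$ can be closed up using Lemma~\ref{lem:connect} with $\delta=\delta_0$. The resulting curve has $\Delta\theta_1>0$ by Proposition~\ref{prop:section}, so $\Delta\theta_1(x)\ge-C$. The claim follows because $\Delta\theta_1(\beta)=q$.

{\em Step 4. Deep arcs near $\gamma_1$ have bounded action.} For such an arc $x$, equation \eqref{eqn:theta2} gives $\Delta\theta_2(x)\ge c\A(x)$. Every other deep arc has bounded action by Step 3, and hence has $\Delta\theta_2\ge-C$. Near $\hat\gamma_2$ this is Lemma~\ref{lem:winding}, and on the remaining tubes $\theta_2$ is Lipschitz. The claim follows because $\Delta\theta_2(\beta)=p$.
\end{proof}

\section{Two or infinitely many closed characteristics}
\label{sec:proof}

We now put the pieces together. The plan is Franks's: two different rotation numbers in an annulus force a periodic point with an intermediate one \cite{Franks88,Franks92}. One rotation number comes from an extra component, and the other is the average rotation number \eqref{eqn:flux}.

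\subsection{Choice of constants}
\label{sec:choices}

Suppose, to get a contradiction, that there is an extra component $\hat\gamma$. Each extra component has a rational slope $\Delta\theta_2/\Delta\theta_1$, while $lA_2/A_1$ is irrational. Choose a fraction $p/q$ in lowest terms, with $q\ge1$, which lies strictly between $lA_2/A_1$ and the slope of $\hat\gamma$, and which is not the slope of any extra component. Let
\[
\zeta=(q,p),\qquad\psi=\pm(q\theta_2-p\theta_1),
\]
with the sign chosen so that $\Delta\psi(\hat\gamma)>0$. By \eqref{eqn:flux} there is $c_0>0$ such that, for large $k$,
\begin{equation}
\label{eqn:negative}
\int_Vd\psi(R_k)\,\mu_k\le-2c_0 .
\end{equation}
We have $|d\psi(R_k)|\le C/d$, and $1/d$ is integrable. So we can now fix $\rho$ such that, for all $k$,
\begin{equation}
\label{eqn:rho}
\int_{\{d<2\rho\}}|d\psi(R_k)|\,\mu_k\le c_0 .
\end{equation}
This determines $\delta_0$, and then the bound $T$ of Proposition~\ref{prop:bound}.

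Finally, we choose $\delta\le\delta_0/2$ so small that
\begin{equation}
\label{eqn:delta}
\begin{gathered}
\text{a closed $\delta$-curve of action at most $T$ that meets $\{d\ge\rho\}$}\\
\text{lies in the tube around some $\gamma_j\not\subset P$.}
\end{gathered}
\end{equation}
This is possible by Lemma~\ref{lem:compact}(a).

\subsection{A closed curve of slope $p/q$}

\begin{lemma}
\label{lem:arcs}
For each $D>0$ there is $r>0$ such that, for all large $k$, there are $\delta$-admissible arcs $x_-$ and $x_+$ in $V_r$, with endpoints in $\widehat Z$, such that $\Delta\psi(x_-)\le-D$ and $\Delta\psi(x_+)\ge D$.
\end{lemma}

\begin{proof}
{\em The arc $x_-$.} Fix $N>0$. For almost every $x\in V$, follow the $R_k$-trajectory of $x$ for time $N$, and keep the part between its first and last visits to $\widehat Z$. Let $F(x)$ be the increment of $\psi$ along this part, with $F(x)=0$ if there is no visit. The discarded parts lie in $\{d<2\rho\}$. By invariance of $\mu_k$, together with \eqref{eqn:negative} and \eqref{eqn:rho},
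\[
\int_VF\,\mu_k\le-c_0N .
\]
The integral of $|F|$ over $B_k(r,N)$ is at most $CN$ times the largest integral of $1/d$ over a set of measure $\mu_k(B_k(r,N))$. By \eqref{eqn:bad}, this tends to zero with $r$, uniformly in $k$. So for small $r$, independent of $k$, some $x\notin B_k(r,N)$ has $F(x)\le-c_0N/(2\mu_k(M))$. Taking $N$ large gives $x_-$.

{\em The arc $x_+$.} If $\hat\gamma$ does not lie over $P$, go many times around a closed $\delta$-curve close to $\hat\gamma$, provided by Lemma~\ref{lem:compact}(c).

Suppose instead that $\hat\gamma$ lies over $\gamma_j\subset P$. The tube around $\hat\gamma$ is contained in $V_r$, and $\Delta\psi(x)\ge c\A(x)-C$ for $\delta$-curves $x$ in it. So it is enough to find arbitrarily long arcs of $R_k$-trajectories in the tube around $\gamma_j$ with both endpoints in $Z$. We use a classical argument of Birkhoff.

Given $N$, consider the set of points of $S$ whose trajectory stays in the part $\{d<5\rho/2\}$ of this tube during $[-N,N]$. This set is open and is not all of $S$. For large $k$ it is nonempty, since it contains a closed orbit by Lemma~\ref{lem:persist} or Lemma~\ref{lem:irrational}. The trajectory of one of its boundary points stays in $\{d\le5\rho/2\}$ during $[-N,N]$ and touches $\{d=5\rho/2\}$. So there is a point with $d=5\rho/2$ whose forward or backward trajectory stays in $\{d\le5\rho/2\}$ for time $N$.

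By Poincar\'e recurrence, there is a nearby recurrent point with $d>2\rho$ whose trajectory stays in $\{d<3\rho\}$ for time $N$ in the same direction. Follow it for time $N$, and then continue until it is next in $Z$. This is the required arc.
\end{proof}

\begin{lemma}
\label{lem:loop}
There is $r>0$ such that, for all large $k$, the interior of $V_r$ contains a closed $\delta$-admissible curve $\Lambda$ which meets $\widehat Z$ and has class $\nu\zeta$ for some integer $\nu\ge1$.
\end{lemma}

\begin{proof}
Fix a base point in $\widehat Z$. Use Lemma~\ref{lem:connect} to extend $x_\pm$ to closed curves $\Lambda_\pm$ through the base point. The added arcs contribute a bounded amount to $\Delta\psi$. So if $D$ is large, the integers $a_\pm=\pm\Delta\psi(\Lambda_\pm)$ are positive. Both curves lie in the interior of $V_r$ for some $r$ independent of $k$.

Let $\Lambda$ follow $\Lambda_+$ exactly $a_-$ times and then $\Lambda_-$ exactly $a_+$ times. Then $\Delta\psi(\Lambda)=0$. Since $\zeta$ is primitive, the class of $\Lambda$ is $\nu\zeta$ for an integer $\nu$. Proposition~\ref{prop:section} gives $\nu\ge1$.
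\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We continue to assume that there are finitely many prime closed characteristics and that there is an extra component. Fix $r<\rho$ as in Lemma~\ref{lem:loop}. Take $k$ so large that all the preceding statements hold, and so that every closed orbit of $\lambda_k$ in $\{d\le\rho\}$ with action at most $T$ lies in $\{d<r\}$. The latter is possible by Lemma~\ref{lem:compact}.

Apply Proposition~\ref{prop:section} to the projection of $\Lambda$ to $S$. We obtain a contact form $\lambda'$ for which $e_k$ bounds a section and $b_k$ is a closed orbit. The Reeb flow of $\lambda'$ lifts to $V_k$. The lifted flow has a closed orbit $\Lambda'$, possibly multiply covered, which lies in $V_r$ and has class $\nu\zeta$.

{\em Step 1. No closed orbit of class $\zeta$ meets $V_r$.} Let $\beta$ be a closed orbit of class $\zeta$. By Proposition~\ref{prop:bound}, $\A(\beta)\le T$. It does not lie in the tube around an extra component, because no extra component has slope $p/q$. By \eqref{eqn:delta}, $\beta$ therefore lies in $\{d<\rho\}$, in the tube around $\gamma_1$ or $\hat\gamma_2$. There $\lambda'=\lambda_k$, so $\beta$ lies in $\{d<r\}$ and misses $V_r$.

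{\em Step 2. Some closed orbit of class $\zeta$ meets $V_r$.} Let $W$ be the universal cover of $V_k$, with deck group $\Z^2$. By \eqref{eqn:annulus}, the space $\mathcal O$ of trajectories in $W$ is the universal cover of an open annulus, so it is a plane. Let $\pi:W\to\mathcal O$ be the projection. The deck transformation $\zeta$ induces an orientation-preserving homeomorphism $G$ of $\mathcal O$. Since $q>0$, the fixed points of $G$ are exactly the lifts of closed orbits of class $\zeta$.

Let $W_r\subset W$ be the preimage of $V_r$. It is connected and simply connected, because $V_r\subset V_k$ is a homotopy equivalence. Suppose that no closed orbit of class $\zeta$ meets $V_r$. Then $\pi(W_r)$ lies in one component $\mathcal U$ of $\mathcal O\setminus\operatorname{Fix}(G)$. We have $G(\mathcal U)=\mathcal U$, since $W_r$ is invariant under $\zeta$.

The universal cover $\widetilde{\mathcal U}$ is again a plane. Lift $\pi|_{W_r}$ to a map $\tilde\pi:W_r\to\widetilde{\mathcal U}$, and let $\widetilde G$ be the lift of $G$ that satisfies $\widetilde G\circ\tilde\pi=\tilde\pi\circ\zeta$. A lift of $\Lambda'$ is a trajectory in $W_r$ that is invariant under $\nu\zeta$, and $\tilde\pi$ is constant on it. So $\widetilde G^\nu$ has a fixed point.

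By Brouwer's lemma \cite{Brouwer}, an orientation-preserving homeomorphism of the plane with a periodic point has a fixed point. So $\widetilde G$ has a fixed point. Its image in $\mathcal U$ is a fixed point of $G$, which is impossible.

{\em Step 3.} Steps 1 and 2 contradict each other, so there is no extra component. Hence $n=2$, and the preimage of $\gamma_2$ in $M$ is $\hat\gamma_2$ alone. The ratio $A_2/A_1$ is irrational by Lemma~\ref{lem:irrational}.

By \eqref{eqn:annulus}, the exterior of $\gamma_1\cup\gamma_2$ is finitely covered by $T^2\times[0,1]$. It has two boundary tori, so it is itself $T^2\times[0,1]$. Therefore $\gamma_1\cup\gamma_2$ is a Hopf link.
\end{proof}

\end{document}
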